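# Unirationality of del Pezzo varieties of degree one in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth double Veronese cone over an algebraically closed field of characteristic $p\ge5$ is unirational. We also prove that every del Pezzo surface over a sufficiently large finite field of odd characteristic is unirational. Both results come from writing a del Pezzo surface of degree one as the Jacobian of Halphen pencils on other such surfaces.

## 1. Introduction

A *del Pezzo variety of degree one* and dimension $n$ is a smooth sextic
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6\quad\text{in }\mathbb P(1^n,2,3),$$
where $a_i$ is a form of degree $i$ in $n$ variables. For $n=3$ it is a smooth *double Veronese cone*. Whether these varieties are unirational is an old question, both for $n=2$ over non-closed fields and for $n=3$ over algebraically closed fields.

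### Previous results

Over finite fields, all del Pezzo surfaces of degree at least $2$ are unirational. This combines work of Segre, Manin, Kollár, Knecht and Pieropan with [STV] and [FvL].

In degree one, Kollár and Mella [KM] proved unirationality when the Picard rank is at least $2$ and the characteristic is not $2$. The first unirational examples of Picard rank one, over $\mathbb Q$, $\mathbb F_5$ and $\mathbb C(t)$, are due to Cheltsov, Loginov, Orlov and Prokhorov [CLOP], who also settled the case of $\mathbb R$. They show that their construction misses some Galois actions on the Picard group.

Massarenti [Ma] gave the first smooth unirational double Veronese cones, over $\mathbb C$. For singular ones see [Pr]. To my knowledge, the general double Veronese cone was not known to be unirational in any characteristic, and the question for surfaces was open over every finite field.

### New results

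**Theorem A.** Over an algebraically closed field of characteristic $p\ge5$, every del Pezzo variety of degree one and dimension $n\ge3$ is unirational.

A field is *PAC* if every geometrically integral variety over it has a rational point. Infinite algebraic extensions of finite fields are PAC [FJ, Ch. 11].

**Theorem B.** There is a constant $q_0$ such that, for every odd $q\ge q_0$, every del Pezzo surface of degree one over $\mathbb F_q$ is unirational over $\mathbb F_q$. The same holds over every perfect PAC field of characteristic $p>2$.

Thus, among all del Pezzo surfaces over all finite fields of odd characteristic, at most finitely many fail to be unirational. Theorems A and B rest on the next two results.

**Theorem C.** Let $X$ be a del Pezzo surface of degree one over a perfect field $k$ of characteristic $p>0$. Suppose that $|-K_X|$ has a cuspidal member defined over $k$. If $p\le3$, suppose also that it has a nodal member over $\bar k$. Then $X$ is unirational over $k$.

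**Theorem D.** Let $X,X'$ be del Pezzo surfaces of degree one over a perfect PAC field $k$ of characteristic $\ne2$. Suppose there is a Galois-equivariant isometry between their geometric lattices $K_X^\perp$ and $K_{X'}^\perp$. Then there is a dominant rational map $X'\dashrightarrow X$ over $k$.

The proof gives no numerical value for $q_0$, and Theorem B leaves small $q$ and even $q$ open. We do not claim that the parametrizations are separable, and we prove no unirationality statement in characteristic zero.

### Method and credits

Ahmadinezhad, Cheltsov, Park and Shramov [ACPS] obtain a $28$-nodal double Veronese cone from the two invariants of a varying binary quartic. Geometrically, it is the Jacobian of a family of genus one curves on an auxiliary del Pezzo surface.

We apply this idea to Halphen pencils of index $m$. The auxiliary surface then has degree one again, so the construction can be iterated. For $m=2$ the pencil is again a family of curves $y^2=(\text{binary quartic})$, and iteration gives Theorem D. For $m=p$ the auxiliary surface moves in a rational family, which gives Theorem C.

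Passing unirationality to a Jacobian by an Abel–Jacobi map is the method of [DG] and [CLOP]. Zou [Zo] sweeps out supersingular K3 surfaces by Abel–Jacobi images of multisections of moving torsors, and Section 4 uses the same principle. Additive multiple fibres on rational elliptic surfaces were studied in [HL]. The period description in Section 2 is classical (Pinkham, Looijenga, Mérindol). Computations close to Proposition 3.1 appear in [Rai].

## 2. Periods

Let $X$ be a del Pezzo surface of degree one over a perfect field $F$. We use the following standard facts [De, SS].

- The pencil $|-K_X|$ has one base point $o$, and all its geometric members are integral.
- Blowing up $o$ gives an elliptic surface $J\to\mathbb P^1$ with a section. We write $\mathcal E$ for its generic fibre.
- The lattice $\Lambda_X=K_X^\perp\subset\operatorname{Pic}X_{\bar F}$ is $E_8(-1)$. Its vectors of square $-2$ are called *roots*.
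- Restriction identifies $\Lambda_X$ with $\mathcal E(\bar F(t))$.
- Every geometrically rational, relatively minimal elliptic surface with a section and geometric Mordell–Weil rank $8$ arises in this way.

A *pair* $(X,E)$ consists of such a surface and a smooth or cuspidal member $E\in|-K_X|$ defined over $F$. A *period* $(G,\Lambda,\phi)$ consists of:

- an $F$-group $G$ that is an elliptic curve or $\mathbb G_a$;
- a lattice $\Lambda\cong E_8(-1)$ with a continuous Galois action;
- an equivariant homomorphism $\phi:\Lambda\to G(\bar F)$ that kills no root.

**Lemma 2.1.** The assignment $(X,E)\mapsto(\operatorname{Pic}^0E,\Lambda_X,\text{restriction})$ is an equivalence between pairs and periods, with isomorphisms as morphisms.

*Proof.* By Galois descent we may assume $F=\bar F$. The group $G$ determines a pointed curve $(E,o)$ with $E^{\rm sm}=G=\operatorname{Pic}^0E$. Extend $\phi$ to a map $\mathbb Z\kappa\perp\Lambda\to\operatorname{Pic}E$, where $\kappa^2=1$, by $\kappa\mapsto\mathcal O(o)$. Choose an orthogonal basis $h,e_1,\dots,e_8$ with $h^2=1$, $e_i^2=-1$ and $\kappa=3h-\sum e_i$.

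The bundle $\phi(h)$ embeds $E$ in $\mathbb P^2$, and $\phi(e_i)=\mathcal O(p_i)$ for unique smooth points $p_i$. The condition that no root is killed says exactly that the $p_i$ are distinct, no three are collinear, no six lie on a conic, and no cubic through all eight is singular at one of them. Blowing them up gives a pair with the given period.

On a del Pezzo surface of degree one, every such basis comes from a contraction to $\mathbb P^2$. So this construction recovers any pair from its period, and every isomorphism of periods lifts. The lift is unique, since an automorphism acting trivially on $\operatorname{Pic}X$ descends to $\mathbb P^2$ and fixes four points in general position. ∎

We write $X(G,\phi)$ for the surface with this period.

## 3. The Jacobian of a Halphen pencil

Let $(X',E')$ be a pair over $F$ with period $(G',\Lambda,\phi')$. Let $N\in G'(F)$ have prime order $m$, possibly equal to the characteristic. Put $G=G'/\langle N\rangle$, and assume that the induced map $\phi:\Lambda\to G(\bar F)$ kills no root.

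Let $P\in E'(F)$ be the smooth point with $\mathcal O_{E'}(o-P)=N$. Let $Y$ be the blow-up of $X'$ at $P$, with exceptional curve $R\cong\mathbb P^1_F$. We also write $E'$ for its strict transform.

**Proposition 3.1.** The system $|-mK_Y|$ defines a morphism $f:Y\to\mathbb P^1$ whose generic fibre $Y_\eta$ is smooth of genus one. One fibre is $mE'$, all other geometric fibres are integral, and $R$ has degree $m$ over $\mathbb P^1$.

The Jacobian fibration of $f$ is $F$-isomorphic to the elliptic surface $J$ of $X(G,\phi)$, with $mE'$ corresponding to the distinguished anticanonical curve. In particular,
$$\pi:Y\dashrightarrow J,\qquad y\longmapsto[\,my-R_\eta\,]$$
gives a dominant $F$-rational map $X'\dashrightarrow X(G,\phi)$.

*Proof.* All identifications below are canonical, hence Galois-equivariant. We therefore compute over $\bar F$.

*Step 1: the pencil.* We have $E'\sim-K_Y$, $\mathcal O_{E'}(E')=N$ and $R\cdot E'=1$. If $m\nmid i$, then $N^i$ has no cohomology. The sequences
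$$0\to\mathcal O_Y((i-1)E')\to\mathcal O_Y(iE')\to N^i\to0$$
show that $|mE'|$ is a pencil without base points. Filtering $\mathcal O_{mE'}$ with quotients $N^{-i}$ gives
$$h^0(\mathcal O_{mE'})=1,\qquad \operatorname{Pic}^0(mE')=\operatorname{Pic}^0(E').$$
In particular, $f$ has connected fibres.

Note that $K_Y^\perp=\Lambda\oplus\mathbb ZE'$. A component of a reducible fibre would be a $(-2)$-curve disjoint from $E'$. Its class would be $\alpha+iE'$ with $\alpha$ a root and $\phi'(\alpha)\in\langle N\rangle$, which is excluded. If another fibre is $rD$, then $D\sim(m/r)E'$ because $E'$ is primitive. Then $N^{m/r}$ is trivial, so $r=1$.

Hence restriction gives an isomorphism $\Lambda\cong\operatorname{Pic}^0(Y_\eta)$. This group is not torsion, so $f$ is not quasi-elliptic and $Y_\eta$ is smooth. By Tsen's theorem, $\Lambda$ is the Mordell–Weil group of the Jacobian.

*Step 2: the Néron model.* We use the following theorem of Raynaud ([Ray, §§5, 6, 8]; see also [BLR, §9.5]). Let a smooth projective surface be fibred over a curve, with smooth generic fibre and with $h^0(\mathcal O)=1$ on every fibre. Then the total degree zero part $\mathcal P$ of the relative Picard functor is a smooth algebraic space. The closure $\mathcal K$ of its unit section is étale over the base, with fibres generated by the classes of fibre components. The quotient $\mathcal P/\mathcal K$ is the Néron model of the Jacobian.

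In our case the Néron model has Lie algebra $R^1f_*\mathcal O_Y$. This line bundle has degree $-1$, since $\chi(\mathcal O_Y)=1$. So the Jacobian fibration $J$ is a rational elliptic surface. It has Mordell–Weil rank $8$, and hence comes from a del Pezzo surface $X$ of degree one.

At the multiple fibre, the Néron model has fibre $\operatorname{Pic}^0(E')/\langle N\rangle=G$. The section $\lambda\in\Lambda$ specializes there to $\phi(\lambda)$.

*Step 3: the isomorphism $\Lambda\cong\Lambda_X$ is an isometry.* Take a finite cover of $\mathbb P^1$, of degree $d$, over which $Y_\eta$ has a point. The base changes of $Y$ and $J$ are birational. Choose a common smooth projective model $W$, with morphisms of degree $d$ to $Y$ and $J$.

Let $D_1,D_2$ be the pull-backs to $W$ of corresponding classes. They agree on the generic fibre, so $D_1-D_2$ is vertical. All fibres of $Y$ and $J$ are irreducible, so by the projection formula each $D_i$ is orthogonal to every vertical curve. Thus $D_1^2=D_2^2$, and we divide by $d$.

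So $X$, with its distinguished curve, has period $(G,\Lambda,\phi)$, and Lemma 2.1 gives $X\cong X(G,\phi)$. Finally, $\pi$ is a twist of multiplication by $m$ on the generic fibre, so it is dominant. ∎

## 4. Proof of Theorem C

Let $(\mathbb G_a,\Lambda,\psi)$ be the period of $X$ with its cuspidal curve. If $X$ has no nodal anticanonical curve over $\bar k$, then $p\ge5$, and we claim that $X_{\bar k}$ has the form
$$y^2=x^3+B,\qquad B\text{ a squarefree binary sextic.}\tag{1}$$
Indeed, write $y^2=x^3+Ax+B$. Each root of the discriminant is a root of both $A$ and $B$. By smoothness it is a simple root of $B$, hence a double root of the discriminant. So the quartic form $A$ has six roots and vanishes.

### A moving Halphen pencil

Let $\mathfrak t=\operatorname{Hom}(\Lambda,\mathbb G_a)$. By Hilbert 90 this is an $8$-dimensional vector group over $k$, and $\psi\in\mathfrak t(k)$. Composition with $x\mapsto x^p-x$ is an étale isogeny of $\mathfrak t$.

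Let $U$ be the identity component of the preimage of the line spanned by $\psi$. It is a smooth connected unipotent group of dimension one. Since $k$ is perfect, $U\cong\mathbb G_a$.

Write $k(U)=k(v)$, let $F$ be its perfect closure, and put $\Omega=\bar F$. The generic point of $U$ is an element $\phi'\in\mathfrak t(F)$ such that
$$\phi'(\lambda)^p-\phi'(\lambda)=u\,\psi(\lambda)\qquad(\lambda\in\Lambda),\tag{2}$$
where $u\in k(v)$ is nonconstant.

Apply Proposition 3.1 to $\phi'$ with $N=1$ and $m=p$. The map $x\mapsto(x^p-x)/u$ identifies $\mathbb G_a/\langle1\rangle$ with $\mathbb G_a$ and takes $\phi'$ to $\psi$. We obtain a surface $Y$ over $F$ with Jacobian fibration $J_F$, and a map $\pi:R=\mathbb P^1_F\to J_F$.

This map is defined over $k(v^{1/p^e})$ for some $e$. It therefore gives a $k$-rational map
$$\mathbb A^1\times\mathbb P^1\dashrightarrow J.\tag{3}$$
It remains to prove that (3) is dominant. From now on we view $Y$ over $\Omega$ and $\mathcal E$ over $\bar k(t)$.

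**Claim.** The curve $Y_\eta$ does not descend from $\Omega(t)$ to $\bar k(t)$.

If it did, then its relatively minimal model $Y$ would descend to $\bar k$. So would $\operatorname{Pic}Y$ and the unique anticanonical curve $E'$. The image of $K_Y^\perp\to\operatorname{Pic}^0E'=\Omega$ would then lie in a one-dimensional $\bar k$-subspace. But this image contains $1$, and it contains $\phi'(\alpha)$ for each root $\alpha$. By (2), $\phi'(\alpha)$ is transcendental over $\bar k$. This proves the Claim.

### The map $R\to\mathbb P^1$ is separable

Suppose instead that it is purely inseparable of degree $p$.

*First assume that $J$ has a nodal fibre.* Then $\mathcal E$ is ordinary. Let $S\subset\mathbb P^1_{\bar k}$ be the open set of smooth ordinary fibres, and let $\mathcal N$ be the kernel of the relative Frobenius of $J$ over $S$.

Geometrically, the divisor $R_\eta$ is $p$ times a point, so it is a coset of $\mathcal N$. Taking closures, $R|_{S_\Omega}$ is an $\mathcal N$-torsor that induces the $J$-torsor $Y|_{S_\Omega}$.

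There is a Galois étale cover $S'\to S$, of degree dividing $p-1$, over which $\mathcal N\cong\mu_p$. Neither $\mathcal O(S')^\times/p$ nor $\operatorname{Pic}(S')[p]$ changes on passing from $\bar k$ to $\Omega$. The Kummer sequence gives
$$H^1_{\rm fl}(S'_\Omega,\mu_p)=H^1_{\rm fl}(S',\mu_p).$$
The Galois group of the cover has order prime to $p$, so taking invariants gives $H^1_{\rm fl}(S_\Omega,\mathcal N)=H^1_{\rm fl}(S,\mathcal N)$. Thus $Y_\eta$ descends, contrary to the Claim.

*Now assume (1).* Away from $pE'$, the fibration $f$ has étale-local sections, so its fibres are those of $J$. Five of them are cuspidal.

View $df$ as a section of $\Omega^1_Y(2pE')$ and remove its zero along $E'$. We get $\omega\in H^0(\Omega^1_Y(aE'))$ for some integer $a$, with finite zero scheme $Z$ of length
$$c_2(\Omega^1_Y(aE'))=c_2(Y)=12.$$
Each of the five cusps contributes $2$ to this length.

The curve $R$ meets every fibre at a single point, with multiplicity $p\ge5$. A smooth curve meets an ordinary cusp with multiplicity at most $3$. So $R$ misses the five cusps, and $R\cap Z$ has length at most $2$.

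Since $d(f|_R)=0$, the restriction $\omega|_R$ is a nonzero section of the twisted conormal bundle of $R$, which has degree $1+a$. Hence $a\le1$, and $\omega$ gives a nonzero section of $\Omega^1_Y(E')\cong T_Y$. This vector field descends to one on $\mathbb P^2$ that vanishes at four points in general position, which is impossible.

### The map $\pi|_R$ is birational onto its image

Let $y_1,\dots,y_p$ be the points of $R_\eta$ over a separable closure of $\Omega(t)$, and put $Q_i=\pi(y_i)$. Then
$$p(y_i-y_j)=Q_i-Q_j.\tag{4}$$
Since $p$ is prime, either $\pi|_R$ is birational onto its image or all the $Q_i$ coincide. Suppose they coincide. Then the differences $y_i-y_j$ with $i\ne j$ are nonzero separable $p$-torsion points of $\mathcal E$.

If $J$ has a nodal fibre, then $\mathcal E$ is locally a Tate curve whose parameter has valuation $1$. This parameter has no separable $p$-th root, so there are no such torsion points.

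In case (1), the $y_i$ form a torsor under $\mathbb Z/p$, on which the Galois group acts by affine maps. The curve $\mathcal E$ is the twist of a constant curve by $B^{1/6}$. So at each of the six roots of $B$, some element of inertia acts with linear part $-1$. Such a map has $(p+1)/2$ orbits. The ramification divisor of $R\to\mathbb P^1$ therefore has degree at least $6(p-1)/2$. By Riemann–Hurwitz its degree is $2p-2$, a contradiction.

### Conclusion

Suppose that (3) is not dominant. Then $\pi(R)=\Gamma_\Omega$ for a curve $\Gamma\subset J_{\bar k}$, which is separable over $\mathbb P^1$. Let $L$ be the Galois closure of $\bar k(\Gamma)/\bar k(t)$, and put $L_\Omega=\operatorname{Frac}(L\otimes_{\bar k}\Omega)$.

We have $Q_i\in\mathcal E(L)$. By birationality, $y_i\in Y_\eta(L_\Omega)$. By (4), the point $y_i-y_j\in\mathcal E(L_\Omega)$ is algebraic over $L$. Since $L$ is algebraically closed in $L_\Omega$, it lies in $\mathcal E(L)$.

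The torsor $Y_\eta$ is given by the cocycle $\gamma\mapsto\gamma y_1-y_1$ on
$$\operatorname{Gal}(L_\Omega/\Omega(t))=\operatorname{Gal}(L/\bar k(t)).$$
This cocycle takes values in $\mathcal E(L)$, so $Y_\eta$ descends to $\bar k(t)$. This contradicts the Claim and proves Theorem C. ∎

## 5. Proof of Theorem A

Let $V$ be given by $\Phi=x^3+Ax+B-y^2=0$. Since $n\ge3$, the forms $A$ and $B$ have a common zero in $\mathbb P^{n-1}$. Choose coordinates $z,u_1,\dots,u_{n-1}$ in which this point is $u=0$. Then $E=V\cap\{u=0\}$ is a cuspidal curve.

For $a\in\mathbb P^{n-2}$, substituting $u_i=a_it$ gives a sextic surface $S_a\subset\mathbb P(1,1,2,3)$ containing $E$. We show that the general $S_a$ is smooth. This needs an argument, because Bertini's theorem can fail in characteristic $p$.

The singular points of $S_a$ lie in
$$Z=\{\Phi=\Phi_x=\Phi_y=\Phi_z=0\}$$
and satisfy $\sum a_i\Phi_{u_i}=0$. Since $V$ is smooth, the $\Phi_{u_i}$ have no common zero on $Z$. The only point of $Z\cap E$ is the cusp, so the general $S_a$ is smooth along $E$. It now suffices to show that $\dim Z\le n-3$, for then $Z\setminus E$ cannot dominate $\mathbb P^{n-2}$.

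Suppose that a component $Z_1$ has dimension at least $n-2$, and pick $w\in Z_1\setminus E$. Euler's identity gives $\sum u_i\Phi_{u_i}=0$ on $Z$. After a linear change of the $u_i$, we may therefore assume that
$$u(w)=(1,0,\dots,0),\qquad(\Phi_{u_i}(w))_i=(0,1,0,\dots,0).$$
The $n-3$ equations $\Phi_{u_3}=\dots=\Phi_{u_{n-1}}=0$ cut out a subset of $Z_1$ that contains a complete curve $C$ through $w$. On the normalization of $C$,
$$u_1\Phi_{u_1}+u_2\Phi_{u_2}=0.$$
Here $\Phi_{u_1}$ and $\Phi_{u_2}$ have no common zero, and neither $u_1$ nor $\Phi_{u_2}$ vanishes identically. Hence $\operatorname{div}\Phi_{u_2}\le\operatorname{div}u_1$. These divisors have degrees $5d$ and $d$, where $d=\deg\mathcal O_C(1)>0$. This is a contradiction.

So the generic $S_a$ is a del Pezzo surface of degree one over $K=k(\mathbb P^{n-2})$. Its function field is $k(V)$, and it has the cuspidal anticanonical curve $E_K$. By Theorem C it is unirational over the perfect closure of $K$, hence over some $K^{1/p^e}$. This field is purely transcendental over $k$, so $V$ is unirational. ∎

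## 6. Proof of Theorem D

Let $k$ be perfect of characteristic $\ne2$, and fix a lattice $\Lambda\cong E_8(-1)$ with Galois action.

### The correspondence

Let $M$ be the moduli space of del Pezzo surfaces $X$ of degree one with an isometry $\Lambda\cong\Lambda_X$. Over $\bar k$ it is an open subset of $(\mathbb P^2)^4$. These objects have no automorphisms. So $M$ is a fine moduli space with a $k$-structure, and $M(k)$ classifies surfaces over $k$ with an equivariant isometry.

Let $\widehat M$ classify such surfaces together with a smooth anticanonical curve. It is open in a $\mathbb P^1$-bundle over $M$. The construction of Lemma 2.1 works in families. So $\widehat M$ also classifies pairs $(E,\phi)$, where $E$ is an elliptic curve and $\phi:\Lambda\to E$ kills no root.

Let $T$ classify $2$-isogenies $g:E'\to E$ together with a map $\phi':\Lambda\to E'$ such that $g\phi'$ kills no root. There are two étale maps $\hat\sigma,\hat\tau:T\to\widehat M$, given by
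$$\hat\sigma(g,\phi')=(E',\phi'),\qquad\hat\tau(g,\phi')=(E,g\phi').$$
Let $\sigma,\tau:T\to M$ be the induced maps. They are smooth of relative dimension one. By Proposition 3.1, a point $h\in T(k)$ gives a dominant $k$-rational map from the surface $\sigma(h)$ to the surface $\tau(h)$.

**Lemma 6.1.** All fibres of $\sigma$ and $\tau$ are geometrically irreducible curves. In particular, $T$ is geometrically irreducible.

*Proof.* Let $X$ be given by $y^2=\Phi(t,x)$ over an algebraically closed field $\Omega$. Both fibres over $X$ are étale over the pencil $\mathbb P^1$. It suffices to show that each has exactly one point over $\operatorname{Spec}\Omega(t)$.

The branch curve $\Phi=0$ is a smooth ample divisor on the quadric cone, so it is irreducible. Thus the points of order two on $\mathcal E$ form a single closed point $(\theta,0)$, with residue field $K'=\Omega(t)(\theta)$. No root maps to such a point, since $\mathcal E(\Omega(t))=\Lambda$ is torsion-free. This settles $\sigma$.

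By duality, the $2$-isogenies with target $\mathcal E$ also form a single point with residue field $K'$. Lifting $\lambda\in\Lambda$ through this isogeny amounts to extracting a square root of $x(\lambda)-\theta$. The descent map
$$\Lambda/2\Lambda=\mathcal E(\Omega(t))/2\longrightarrow K'^\times/K'^{\times2},\qquad\lambda\mapsto x(\lambda)-\theta,$$
is injective [Ca, §§14–15]. By Kummer theory, the $2^8$ lifts of $\phi$ are conjugate over $K'$. This settles $\tau$. ∎

For an elliptic curve $E$ over an algebraically closed field $\Omega\supset\bar k$, put $A_E=\operatorname{Hom}(\Lambda,E)\cong E^8$. The map
$$\mu_E:A_E\dashrightarrow M_\Omega,\qquad\phi\mapsto X(E,\phi),$$
is dominant. Indeed, by Lemma 2.1 the surfaces with a cuspidal anticanonical curve depend on at most $7$ parameters. So on a general surface all singular anticanonical curves are nodal. Its $j$-map is then surjective, and some member is isomorphic to $E$.

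### No invariant subvarieties or covers

**Lemma 6.2.** Suppose that subsets $S_E,S'_E\subset A_E(\Omega)$ are given for all $E$ in a class closed under isogeny. Suppose that $g^{-1}(S_E)=S'_{E'}$ for every $2$-isogeny $g:E'\to E$ in the class. Then each $S_E$ is empty or Zariski dense.

*Proof.* We show by induction on $r$ that every $S_E$ is stable under translation by $A_E[2^r]$. This is trivial for $r=0$.

Assume it for $r$. Then $S'_{E'}$ is stable under $\operatorname{Hom}(\Lambda,[2^r]^{-1}\ker g)$ for each of the three $2$-isogenies $g$ with source $E'$. These groups generate $A_{E'}[2^{r+1}]$.

Hence $S_E=g(S'_{E'})$ is stable under
$$g(A_{E'}[2^{r+1}])=\operatorname{Hom}(\Lambda,[2^r]^{-1}\ker g^\vee)$$
for each of the three $2$-isogenies $g$ with target $E$, where $g^\vee$ is the dual isogeny. These groups generate $A_E[2^{r+1}]$, which completes the induction. The lemma follows because $A_E[2^\infty]$ is dense. ∎

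**Lemma 6.3.** Let $h$ be a scheme point of $T_{\bar k}$ that is the generic point of both its $\sigma$-fibre and its $\tau$-fibre. Then $\sigma(h)$ and $\tau(h)$ are the generic point of $M_{\bar k}$.

*Proof.* By Lemma 6.1, $h$ is the only point in its $\hat\sigma$-fibre and the only point in its $\hat\tau$-fibre. Let $\Omega$ be an algebraic closure of its residue field. For each elliptic curve $E/\Omega$, let $S_E$ be the set of $\phi$ such that $(E,\phi)$ is an $\Omega$-point of $\widehat M$ lying over $\hat\tau(h)$. Define $S'_E$ in the same way from $\hat\sigma(h)$.

Let $g:E'\to E$ be a $2$-isogeny. The conditions $g\phi'\in S_E$ and $\phi'\in S'_{E'}$ each say that $(g,\phi')$ is a point of $T$ lying over $h$. For the second condition, note that $E'$ is then the generic member of a pencil. So $\phi'$ is injective and $g\phi'$ kills no root.

Some $S_E$ is nonempty, hence dense by Lemma 6.2. The dominant map $\mu_E$ sends it into the closure of $\tau(h)$, so $\tau(h)$ is generic. Then $h$ has dimension $9$, and $\sigma(h)$ is generic too. ∎

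**Lemma 6.4.** Let $L,L'$ be finite separable extensions of $K=\bar k(M)$. If
$$L\otimes_{K,\tau}\bar k(T)\cong L'\otimes_{K,\sigma}\bar k(T)$$
over $\bar k(T)$, then $L=K$.

*Proof.* Let $\Omega$ be an algebraic closure of the function field of the space of plane cubics over $\bar k$. Consider the elliptic curves $E/\Omega$ with $j(E)\notin\bar k$. Pull back $L$ and $L'$ by $\mu_E$, and normalize $A_E$ in the resulting étale algebras. Let $S_E$ and $S'_E$ be the two branch loci. They are proper closed subsets of $A_E$.

Let $g:E'\to E$ be a $2$-isogeny. Since $\mu_{E'}$ is dominant over $\Omega$ and $j(E')\notin\bar k$, the map $\phi'\mapsto(g,\phi')$ sends the generic point of $A_{E'}$ to that of $T_{\bar k}$. The map $A_{E'}\to A_E$ is étale, so the hypothesis gives $g^{-1}(S_E)=S'_{E'}$. By Lemma 6.2, every $S_E$ is empty.

Suppose that $L\ne K$. The variety $(\mathbb P^2)^8$ is birational to $M\times\mathrm{PGL}_3$ over $\bar k$, so $L$ defines a nontrivial connected normal cover of it. By simple connectedness and purity, this cover is branched along a nonempty divisor $D$.

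Let $I$ be the variety of smooth plane cubics with eight distinct ordered points on them. Such points impose independent conditions on cubics, so $I\to(\mathbb P^2)^8$ is smooth. The induced cover of $I$ is therefore branched along the preimage of $D$.

Let $E/\Omega$ be the generic cubic, with a chosen origin, and let $I_E$ be the corresponding fibre of $I$. For distinct $p_i\in E$, the complete curve
$$\{(p_1+x,\dots,p_8+x):x\in E\}$$
lies in $I_E$. It has positive degree on every factor $\mathbb P^2$, so it meets $D$.

Whether a generically étale cover of a smooth variety extends to a finite étale cover is unchanged by algebraic extension of the ground field. So the cover of $I_E$ defined by $L$ is branched. But $I_E\dashrightarrow M_\Omega$ factors through the dominant period morphism $I_E\to A_E$, and the cover of $A_E$ is étale. This is a contradiction. ∎

### Joining two surfaces

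Let $x,x'\in M(k)$ be the points given by $X,X'$. Put $F_0=k$ and $x_0=x$. Given $x_r\in M(F_r)$, let $F_{r+1}$ be the function field of the curve $\tau^{-1}(x_r)$. Let $x_{r+1}\in M(F_{r+1})$ be the image of its generic point under $\sigma$. Define $F'_r$ and $x'_r$ in the same way from $x'$, with $\sigma$ and $\tau$ exchanged.

By Lemma 6.1, all these fields are regular extensions of $k$. By Lemma 6.3, the dimension of the image of $x_r$ in $M$ rises at each step until it reaches $8$. The same holds for $x'_r$. So for $r\ge8$ the points $x_r$ and $x'_r$ embed $k(M)$ in $F_r$ and $F'_r$.

Recall that a field extension $F/K$ is *primary* if $K$ is separably closed in $F$. In that case, for any extension $K'/K$, the scheme $\operatorname{Spec}(F\otimes_KK')$ is irreducible and its generic residue field is primary over $K'$. A tower of primary extensions is primary.

**Claim.** For some $r\ge8$, the extension $F_r/k(M)$ is primary.

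Since $F_r/k$ is regular, we may check this with $k=\bar k$. Put $K=k(M)$, and let $L_r$ be the separable closure of $K$ in $F_r$. It is finite over $K$. We have
$$F_{r+1}=\operatorname{Frac}\big(F_r\otimes_{K,\tau}k(T)\big),$$
and $k(T)$ is regular over $K$ through both $\sigma$ and $\tau$.

Since $F_r/L_r$ is primary, the separable closure of $k(T)$ in $F_{r+1}$ is the field $L_r\otimes_{K,\tau}k(T)$. It contains the field $L_{r+1}\otimes_{K,\sigma}k(T)$. Hence $[L_{r+1}:K]\le[L_r:K]$. For some $r$ equality holds, and then these two fields coincide. Lemma 6.4 gives $L_r=K$, which proves the Claim.

For this $r$, let $F$ be the generic residue field of $F_r\otimes_{k(M)}F'_8$. It is primary over $F'_8$, hence over $k$. Since $k$ is perfect, $F/k$ is regular. In $M(F)$ we have $x_r=x'_8$. Joining the two chains gives an $F$-point of the $k$-scheme
$$\{(h_1,\dots,h_{r+8})\in T^{r+8}:\ \sigma(h_1)=x',\ \ \tau(h_i)=\sigma(h_{i+1}),\ \ \tau(h_{r+8})=x\}.$$
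The closure of this point is a geometrically integral $k$-variety. If $k$ is PAC, it has a $k$-point. Composing the corresponding maps from Proposition 3.1 gives a dominant map $X'\dashrightarrow X$. This proves Theorem D. ∎

## 7. Proof of Theorem B

Call a del Pezzo surface of degree one over a field of characteristic $\ne2$ *good* if it has a cuspidal anticanonical curve over that field. In characteristic $3$ we also require a nodal one over the algebraic closure.

**Lemma 7.1.** Over an infinite perfect field $k$ of characteristic $\ne2$, every Galois lattice $\Lambda\cong E_8(-1)$ is the lattice of a good surface.

*Proof.* The $k$-points of the vector group $\mathfrak t=\operatorname{Hom}(\Lambda,\mathbb G_a)$ are dense. Choose $\psi\in\mathfrak t(k)$ killing no root, and take $X(\mathbb G_a,\psi)$.

In characteristic $3$ we also need a nodal member. This is an open condition on $\psi$: the nodal members form an open subset of the discriminant scheme, which is finite and flat over the base. The condition is nonempty, because for a squarefree quintic $f$ the surface $y^2=x^3+x^2+f(t)$ is smooth in characteristic $3$. It has a cuspidal member at $t=\infty$ and nodal members at the roots of $f$. ∎

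By Lemma 7.1 and Theorem D, every del Pezzo surface of degree one over a perfect PAC field of characteristic $\ne2$ is dominated by a good surface. In positive characteristic, good surfaces are unirational by Theorem C. This proves the second assertion of Theorem B.

Suppose the first assertion fails. Then there are non-unirational del Pezzo surfaces $X_i/\mathbb F_{q_i}$ of degree one, with $q_i$ odd and $q_i\to\infty$. Let $k$ be a non-principal ultraproduct of the fields $\mathbb F_{q_i}$. It is perfect and PAC [Ax], and its characteristic, possibly zero, is not $2$. The equations of the $X_i$ define a del Pezzo surface $X$ over $k$. By the previous paragraph there is a dominant map $X'\dashrightarrow X$ with $X'$ good.

Spread out both surfaces, the cuspidal curve and the map over a finitely generated subring $A\subset k$. After inverting one element, at every point of $\operatorname{Spec}A$ the source is a good surface and the map is dominant.

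Since $A$ is finitely presented, its inclusion in $k$ is induced by homomorphisms $A\to\mathbb F_{q_i}$, defined for almost all $i$ in the sense of the ultrafilter. For almost all $i$ they take the equation of $X$ to that of $X_i$. So some $X_i$ is dominated by a good surface over $\mathbb F_{q_i}$, and is unirational by Theorem C. This contradiction proves Theorem B. ∎
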